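# Tight (In)approximability of Combinatorial Contracts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well optimal contracts can be approximated with value queries in the two models studied by Ezra, Feldman and Schlesinger [EFS24], strengthening all four of their hardness theorems.

In the *multi-agent* setting with submodular success probability functions, they ruled out a $0.7$-approximation. We show that the exact threshold is $1-\omega\approx0.4329$, where $\omega e^{\omega}=1$. This ratio is achievable in polynomial time. Any larger constant is NP-hard to achieve, even for coverage functions, and requires super-polynomially many queries in the oracle model. For XOS functions, we replace their bound of $O(n^{-1/6})$ by the tight bound $\Theta((\log n/n)^{2/3})$.

In the *multi-action* setting, they ruled out constant ratios for submodular functions and $n^{-1/2+\varepsilon}$ for XOS functions. We show that even $2^{-n^{1-\varepsilon}}$ is NP-hard for coverage functions, whereas $2^{-O(n)}$ is achievable for all subadditive functions. For randomized algorithms evaluated in expectation, the threshold is $n^{-1\pm o(1)}$, unless NP = RP.

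## 1 Introduction

A principal who cannot observe effort can still encourage it by paying for results. When effort has a combinatorial structure, choosing the payments becomes a hard optimization problem. We study two standard models of this problem. In both, a project either fails or succeeds, success is worth $1$ to the principal, and a set function $f$ gives the probability of success.

**Setting 1: Multi-agent.** Each of $n$ agents either works or shirks, and the principal promises each a share of the reward [BFNW12, DEFK23]. For submodular $f$, a constant approximation is computable with value queries [DEFK23], and a $0.7$-approximation is NP-hard [EFS24]. For XOS $f$, polynomially many value queries cannot beat $4n^{-1/6}$ [EFS24].

**Setting 2: Multi-action.** One agent is promised a share of the reward and then picks a subset of $n$ actions [DEFK21]. It is NP-hard to obtain a constant ratio for submodular $f$, or a ratio of $n^{-1/2+\varepsilon}$ for XOS $f$ [EFS24].

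### 1.1 Our Results

Throughout, $\omega=0.56714\ldots$ is the solution of $\omega e^\omega=1$, and $\rho=1-\omega=0.43285\ldots$.

**Setting 1: Multi-agent.** Our main result replaces $0.7$ by the optimal constant.

**Theorem (multi-agent, submodular).** *A deterministic polynomial-time algorithm computes a $\rho$-approximation with value queries. For every $\varepsilon>0$, a $(\rho+\varepsilon)$-approximation is NP-hard, even for normalized unweighted coverage functions. Unconditionally, no randomized algorithm achieves $\rho+\varepsilon$ for submodular functions with polynomially many value queries.*

**Theorem (multi-agent, XOS).** *The best ratio achievable with polynomially many value queries is $\Theta((\log n/n)^{2/3})$. It is attained in deterministic polynomial time, and randomization does not improve it.*

**Setting 2: Multi-action.** Here the hardness results hold already for coverage functions, and the algorithms work for all subadditive functions. The bounds therefore apply to both the submodular and the XOS class.

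**Theorem (multi-action, deterministic).** *A ratio of $2^{-O(n)}$ is achievable in polynomial time. For every $\varepsilon>0$, a ratio of $2^{-n^{1-\varepsilon}}$ is not, unless P = NP.*

**Theorem (multi-action, randomized).** *An expected ratio of $\Omega(1/(n\log n))$ is achievable in polynomial time. For every $\varepsilon>0$, an expected ratio of $n^{-1+\varepsilon}$ is not, unless NP = RP.*

These two hardness results use weights written in binary. For the normalized unweighted coverage functions of [EFS24], we show that every inverse-polynomial ratio is NP-hard.

### 1.2 Our Techniques

**Multi-agent, submodular functions.** The reduction of [EFS24] uses the fact that overlapping sets cover little. Overlap also shrinks marginal contributions, which raises payments. We control both effects in Feige's construction. In a no-instance, a team of relative size $x\le1$ earns at most about $1-e^{-x}$ and needs at least about $xe^x$ times the payment of a perfect cover. The threshold arises where $xe^x=1$.

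The algorithm follows the same curve, using greedy additions and pruning. It guesses five agents in advance, and the slack they provide absorbs all rounding errors.

**Multi-agent, XOS functions.** As in [EFS24], we hide a good team behind a symmetric function. Our symmetric function has very small marginals, so a principal who misses the hidden team can afford only a much smaller team.

**Multi-action.** We make the agent solve an independent set problem in which the contract determines which actions are affordable. There are many cost scales, and the scale of any reasonably good contract reveals information about the graph. The reductions never need to evaluate the contract.

### 1.3 Related Work

**Multi-agent settings.** Square-root prices and pruning come from Dütting, Ezra, Feldman and Kesselheim [DEFK23]. Feldman, Schlesinger and Shani [FSS26] improved the submodular ratio to $1/6.128$ with value queries, and to $1/3.287$ with value and demand queries. Our ratio is about $1/2.310$. A PTAS is impossible even with demand queries [DEFK25]. We do not determine the optimal constant in that model.

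Greedy selection with pruning appears in [CCL25]. The closest algorithm to ours is that of Dütting, Li, Talgam-Cohen and Wu [DLTW26, Theorem 4.4 and Appendix D]. It enumerates agents with large payments, selects the others by greedy additions and pruning, and combines the two groups. We have not compared its guarantee with ours, and we claim no priority for this scheme. Our algorithm serves to show that the hardness threshold is attained exactly.

**Multi-action settings.** With best-response queries there is an FPTAS [DEFK25]. Our randomized algorithm adapts the scale estimate of Deng, Li and Liu [DLL26].

**Tools from elsewhere.** We use Feige's proof system [Fei98], a hidden-set function in the style of Nemhauser and Wolsey [NW78], partial enumeration as in [Svi04], and enumeration inside logarithmic blocks as in [Hal00]. Encoding independent sets as coverage minus cost is a known device; see [FIMN13]. The list pruning in Section 6.2 is borrowed from work on membership comparability [Ogi95].

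## 2 Model and Preliminaries

Let $|A|=n$, and let $f:2^A\to[0,1]$ be monotone with $f(\emptyset)=0$. Each $i\in A$ has a cost $c_i\ge0$. We write $f(i)=f(\{i\})$, $S-i=S\setminus\{i\}$, and $f(T\mid S)=f(S\cup T)-f(S)$. For a vector $w$, we write $w(S)=\sum_{i\in S}w_i$.

The function $f$ is:

- *coverage* if each $i$ is associated with a subset of a weighted universe and $f(S)$ is the weight of the union. It is *normalized unweighted* if all weights are equal and sum to $1$.
- *submodular* if $f(i\mid S)$ is nonincreasing in $S$.
- *XOS* if it is a maximum of nonnegative additive functions.
- *subadditive* if $f(S\cup T)\le f(S)+f(T)$ for all $S,T$.

Each class is contained in the next. Algorithms access $f$ by value queries. Running time is measured in $n$ and the bit length of the costs and oracle answers. Scaling $f$ and $c$ by a common factor preserves approximation ratios, so our constructions may let $f$ exceed $1$.

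**Setting 1: Multiple agents.** The least total share that makes a team $S$ work in equilibrium, and the resulting utility of the principal, are [DEFK23]
$$p(S)=\sum_{i\in S}\frac{c_i}{f(i\mid S-i)},\qquad g(S)=(1-p(S))f(S).$$
Here $0/0=0$, and $g(S)=-\infty$ if a member has positive cost and zero marginal. The goal is to maximize $g$.

**Setting 2: Multiple actions.** Given $\alpha\in[0,1]$, the agent picks a set $S_\alpha$ maximizing $\alpha f(S)-c(S)$, breaking ties toward larger $f$. The goal is to find $\alpha$ maximizing $u_P(\alpha)=(1-\alpha)f(S_\alpha)$.

In both settings, OPT is the optimal utility, and a $\beta$-approximation has utility at least $\beta\cdot\mathrm{OPT}$.

**Tools for multiple agents.** Given weights $w$ and a price $\lambda>0$, to *prune* $S$ is to repeatedly delete an agent with $f(i\mid S-i)<\lambda w_i$. Pruning never decreases $f(S)-\lambda w(S)$. The next lemma follows [DEFK23].

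**Lemma 2.1.** *Let $T\subseteq O$ with $p(O)<\infty$, and let $p_T=\sum_{i\in T}c_i/f(i\mid O-i)$. If $f$ is XOS, then $(\sum_{i\in T}\sqrt{c_i})^2\le p_Tf(T)$. If $f$ is submodular, then $(\sum_{i\in T}\sqrt{c_i})^2\le p_Tf(T\mid O\setminus T)$.*

*Proof.* By Cauchy–Schwarz, the left side is at most $p_T\sum_{i\in T}f(i\mid O-i)$. For XOS $f$, take an additive $a\le f$ with $a(O)=f(O)$. Then $f(i\mid O-i)\le a(i)$, so the sum is at most $f(T)$. For submodular $f$, add the members of $T$ to $O\setminus T$ one at a time and telescope. ∎

**Lemma 2.2.** *Fix the costs and a function $f_0$. Let $f_G\ge f_0$ be a random function with $\Pr[f_G(S)\ne f_0(S)]\le\delta$ for every $S$. With probability at least $1-(q+1)\delta$, an algorithm making $q$ queries to $f_G$ outputs a team whose utility is at most the optimum under $f_0$.*

*Proof.* Fix the algorithm's coins and run it on $f_0$. With the stated probability, $f_G$ agrees with $f_0$ on all queries of this run and on its output $S$. In that event, the run on $f_G$ also outputs $S$. Since $f_G(S-i)\ge f_0(S-i)$, the payments under $f_G$ are at least those under $f_0$. ∎

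## 3 An NP-hard Promise Problem for Marginals of Coverage Functions

Let $\Delta(S)=\sum_{i\in S}f(i\mid S-i)$. For a coverage function, this is the weight of the elements covered exactly once. Define
$$\psi(x)=\begin{cases}xe^{-x}&0\le x\le1,\\ 1/e&x\ge1.\end{cases}$$
The function $\psi$ is concave and nondecreasing, and $\psi(x)\ge xe^{-x}$.

**Proposition 3.1.** *Fix $M>1$ and $0<\delta<1/e$. Given $k$ and a normalized unweighted coverage function with $f(i)=1/k$ for all $i$, it is NP-hard to distinguish between the following cases.*

1. *Some set $S$ of size $k$ has $f(S)=1$.*
2. *Every set $S$ with $x=|S|/k\le M$ has $f(S)\le1-e^{-x}+\delta$ and $\Delta(S)\le\psi(x)+\delta$.*

Without the bound on $\Delta$, this is Proposition 3.2 of [EFS24]. The proof is in Appendix A.

## 4 Tight Approximation for Multi-Agent, Submodular $f$

**Theorem 4.1.** *Fix $\varepsilon>0$.*

1. *A $(\rho+\varepsilon)$-approximation for normalized unweighted coverage functions is NP-hard.*
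2. *For infinitely many $n$, every randomized algorithm making $q$ value queries has a submodular instance on which it finds a $(\rho+\varepsilon)$-approximation with probability at most $(q+1)2^{-n^{1/6}}$.*

**Theorem 4.2.** *For submodular $f$, a $\rho$-approximation can be computed in deterministic polynomial time with value queries.*

### 4.1 Hardness of Approximation

**Lemma 4.1.** *For every $\varepsilon>0$, the following holds for all sufficiently small $\delta>0$. Let $f$ be submodular, with $f(i)=1/k$ and $c_i=\omega^2/k^2$ for all $i$. If $f$ satisfies condition (2) of Proposition 3.1 with $M=4$, then $\mathrm{OPT}\le(\rho+\varepsilon/2)(1-\omega^2)$.*

*Proof.* Let $S\neq\emptyset$ have finite payment, and let $x=|S|/k$. By Cauchy–Schwarz,
$$p(S)\ge\frac{\omega^2x^2}{\Delta(S)}.$$
Since $\Delta(S)\le x$, a team with $x>4$ has $p(S)>4\omega^2>1$. For $x\le4$, condition (2) gives
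$$g(S)\le\Gamma_\delta(x):=\max\Big\{0,\,1-\frac{\omega^2x^2}{\psi(x)+\delta}\Big\}\,(1-e^{-x}+\delta).$$
As $\delta\downarrow0$, these continuous functions decrease to a continuous function $\Gamma_0$ with $\Gamma_0(0)=0$. By Dini's theorem, the convergence is uniform on $[0,4]$. It therefore suffices to show that $\Gamma_0\le\rho(1-\omega^2)=0.2936\ldots$.

For $x\ge1$, we have $\Gamma_0(x)\le1-e\omega^2<0.13$. On $(0,1]$,
$$\Gamma_0(x)=(1-\omega^2xe^x)(1-e^{-x})$$
is a product of positive concave functions, so it is log-concave. Using $e^{-\omega}=\omega$, we get
$$\Gamma_0'(\omega)=-\omega(1+\omega)(1-\omega)+(1-\omega^2)\omega=0.$$
Hence the maximum is $\Gamma_0(\omega)=(1-\omega^2)\rho$. ∎

*Proof of Theorem 4.1.* **Part 1.** Apply Proposition 3.1 with $M=4$ and $\delta$ from Lemma 4.1, and set $c_i=\omega^2/k^2$. In case (1), the $k$ sets partition the universe. Every marginal is then $1/k$, so $\mathrm{OPT}\ge1-\omega^2$. In case (2), $\mathrm{OPT}\le(\rho+\varepsilon/2)(1-\omega^2)$. Evaluating $g$ on a $(\rho+\varepsilon)$-approximate team distinguishes the cases. Both $1-\omega^2$ and $\max\Gamma_\delta$ depend continuously on the cost coefficient $\omega^2$, so a nearby rational coefficient works as well.

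**Part 2.** Let $k$ be large, $n=k^3$, $\theta=1-1/k$ and $r=\lceil\sqrt k\rceil$. Use the same costs, and let $G$ be a uniformly random $k$-subset of $A$. Set $\chi(j)=\theta^j$ for $j\le r$, and $\chi(j)=\theta^r(1-\frac{j-r}k)$ for $r\le j\le k$. Define
$$f_0(S)=\min\{\theta,\,1-\theta^{|S|}\},\qquad f_G(S)=\min\{\theta,\,1-\theta^{|S\setminus G|}\chi(|S\cap G|)\}.$$
Write $b=|S\setminus G|$ and $j=|S\cap G|$. Before truncation at $\theta$, the marginal of a new agent is $\theta^{b+\min(j,r)}/k$ if it is in $G$, and $\theta^b\chi(j)/k$ otherwise. Both are nonnegative and nonincreasing in $b$ and $j$. Truncation preserves monotonicity and submodularity, so $f_G$ has both properties, as does $f_0$. By Bernoulli's inequality, $f_G\ge f_0$.

The two functions agree on $S$ unless $|S|<k\ln k$ and $|S\cap G|>r$. For a fixed $S$, this has probability at most $(k\ln k)^r(k/n)^r\le2^{-r}$.

Under $f_0$ we have $\Delta(S)\le x\theta^{|S|-1}\le xe^{-x}/\theta$. Also, $f_0(S)\le1-e^{-x}+o(1)$ uniformly for $x\le4$. Thus Lemma 4.1 applies to $f_0$ for large $k$.

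Under $f_G$, a subset of $G$ of size $k-1$ is unaffected by truncation, and its marginals are at least $\theta^r/k$. Its utility is at least $(1-\omega^2\theta^{-r})\theta^{r+1}=1-\omega^2-o(1)$. Lemma 2.2 and averaging over $G$ complete the proof. ∎

### 4.2 A Matching Algorithm

We use the following procedure. Its input is a monotone submodular function $h$ on a set $B$ with $h(\emptyset)=0$, positive integer weights $w_i$, and parameters $D,W,\mu>0$ and $s\in(0,1)$. We require $h(i)\le\mu$ for all $i\in B$.

> **Greedy.** Set $S=\emptyset$ and $\lambda=sD/W$. While $D-h(S)>sD+\mu$ and some $i\in B\setminus S$ has $h(i\mid S)\ge(D-h(S))w_i/W$, add such an $i$ to $S$, and then prune $S$ with respect to $h$ at price $\lambda$.

**Lemma 4.2.** *Greedy makes at most $DW/\mu$ additions. If some $T\subseteq B$ has $h(T)\ge D$ and $w(T)\le W$, then its output satisfies*
$$h(S)\ge(1-s)D-\mu,\qquad w(S)\le W\ln(1/s),\qquad h(i\mid S-i)\ge\lambda w_i\quad\text{for all } i\in S.$$

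*Proof.* Let $r=D-h(S)$. An addition lowers $r$ by at most $\mu$, so $r\ge sD$ throughout. The potential $h(S)-\lambda w(S)$ starts at $0$ and never exceeds $D$. Deletions do not decrease it, and each addition increases it by at least $(r-sD)w_i/W>\mu/W$. This bounds the number of additions.

We claim that $r\le De^{-w(S)/W}$ throughout. Adding $i$ multiplies $r$ by at most $1-w_i/W\le e^{-w_i/W}$. Deleting $i$ increases $r$ by less than $sDw_i/W\le rw_i/W$, so it multiplies $r$ by at most $e^{w_i/W}$. This proves the claim. Together with $r\ge sD$, it gives the bound on $w(S)$.

By submodularity, $\sum_{i\in T\setminus S}h(i\mid S)\ge r$, so an agent eligible for addition always exists. The procedure therefore stops only when $r\le sD+\mu$. The bound on the marginals holds because the output is pruned. ∎

Set $\eta=1/(500n)$ and $K=n/\eta$, and fix a rational $s\in[\omega+3\eta,\omega+4\eta]$.

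> **Algorithm 1.**
> 1. Record every team of size at most $5$.
> 2. For every $L\subseteq A$ with $|L|=5$ and $m:=f(L)>0$, every $j\notin L$, every integer $1\le W\le n(K+1)$, and every $D\in\{\eta m,2\eta m,\dots,nm\}$:
>    - Let $\mu=m/5$ and $B=\{i\notin L: f(i\mid L)\le\mu,\ c_i\le c_j\}$.
>    - For $i\in B$, let $w_i=\lfloor K\sqrt{c_i/c_j}\rfloor+1$, with $0/0=0$.
>    - Run Greedy on $h=f(\cdot\mid L)$ to obtain $S$.
>    - Record $S\cup L'$ for every $L'\subseteq L$.
> 3. Return the recorded team with the largest $g$.

*Proof of Theorem 4.2.* The running time is polynomial by Lemma 4.2, since $D/\mu\le5n$.

Let $O$ be an optimal team and $F=f(O)$. We may assume $g(O)>0$ and $|O|>5$. Choose five members of $O$ successively, each with the largest marginal over its predecessors. Call this set $L$, and let $m=f(L)$ and $T=O\setminus L$. Then $F\le nm$, and $f(i\mid L)\le m/5$ for all $i\in T$. Let $p_L$ and $p_T$ be the total payments to $L$ and $T$ within $O$, so that $p_L+p_T<1$.

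If $m\ge\rho F$, submodularity gives $g(L)\ge(1-p_L)m\ge\rho\,g(O)$. Assume from now on that $m<\rho F$, which implies $m<F-m$.

Consider the iteration with this $L$, with $j$ a costliest member of $T$, with $W=w(T)$, and with $D$ the largest grid value not exceeding $F-m$. Then $T\subseteq B$ and $(1-\eta)(F-m)\le D\le h(T)$, so Lemma 4.2 applies.

**Step 1: The agents in $S$ are paid at most $p_T$.** In any team $S\cup L'$ with $L'\subseteq L$, each $i\in S$ has marginal at least $\lambda w_i$. Since $c_i\le c_jw_i^2/K^2$, the total payment to $S$ is at most
$$\frac{c_j\,w(S)}{K^2\lambda}\le\frac{c_jW^2}{K^2D}\cdot\frac{\ln(1/s)}s.$$
The choice of weights gives $\sqrt{c_j}\,W/K\le(1+\eta)\sum_{i\in T}\sqrt{c_i}$. By Lemma 2.1, it follows that $c_jW^2/K^2\le(1+\eta)^2p_T(F-m)$. Also, $\ln(1/s)\le\ln(1/\omega)=\omega$. The payment is thus at most
$$\frac{(1+\eta)^2}{1-\eta}\cdot\frac\omega s\,p_T\le\frac{(1+4\eta)\omega}{s}\,p_T\le p_T.$$

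**Step 2: The reward exceeds $\rho F$ with room to spare.** Using $5\eta F\le m/100$ and $\omega-0.21>1/3$,
$$f(S\cup L)\ge m+(\rho-4\eta)(1-\eta)(F-m)-\frac m5\ge\rho F+\Big(\omega-\frac15\Big)m-5\eta F\ge V,$$
where $V:=\rho F+m/3$.

**Step 3: Paying the agents in $L$.** Their marginals may have been reduced by $S$. Let $Z=\sum_{i\in L}\sqrt{c_i}$. If $Z=0$, then $g(S\cup L)\ge(1-p_T)V\ge\rho\,g(O)$. Otherwise, define
$$q=\frac{p_L}{1-p_T}<1,\qquad d=\frac m3+q\rho F,\qquad\gamma=\frac dV<1.$$
By the AM–GM inequality and $V\le\frac43\rho F$,
$$d^2\ge\tfrac43\,qm\rho F\ge qmV.\tag{1}$$

Starting from $S\cup L$, repeatedly delete an agent $i\in L$ whose current marginal is below $d\sqrt{c_i}/Z$. Let $L'$ be the set of survivors, and let $\theta=\sum_{i\in L'}\sqrt{c_i}/Z$. The deletions lose at most $(1-\theta)d$ in reward, so $f(S\cup L')\ge V(1-(1-\theta)\gamma)$.

The survivors are paid at most $\theta Z^2/d$ in total. By Lemma 2.1 and (1),
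$$\frac{\theta Z^2}{d}\le\frac{\theta(1-p_T)qm}{d}\le(1-p_T)\theta\gamma.$$
Combining this with Step 1 gives
$$g(S\cup L')\ge(1-p_T)(1-\theta\gamma)\big(1-(1-\theta)\gamma\big)V\ge(1-p_T)(1-\gamma)V.$$
Finally, $(1-\gamma)V=(1-q)\rho F$, so the right side equals $\rho(1-p_T-p_L)F=\rho\,g(O)$. ∎

## 5 Tight Approximation for Multi-Agent, XOS $f$

We prove a tradeoff between queries and approximation. Taking $\ell=\Theta(\log n)$ gives the theorem stated in the introduction.

**Theorem 5.1.** *For XOS functions, $n\ge 2$ and integer $\ell$, the following hold.*

1. *If $1\le\ell\le n/64$, every randomized algorithm making $q$ value queries has an instance on which it finds a $20(\ell/n)^{2/3}$-approximation with probability at most $(q+1)2^{-\ell}$.*
2. *If $\log_2n\le\ell\le n$, a deterministic algorithm finds an $\Omega((\ell/n)^{2/3})$-approximation with value queries, in time $2^\ell$ times a polynomial.*

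*Proof of part 1.* Let $k=\lfloor(n^2\ell)^{1/3}\rfloor$, so that $16\ell\le k\le n/4$. Let $G$ be a uniformly random $k$-subset of $A$, and let every cost be $1/(2k)$. For nonempty $S$, define
$$f_0(S)=\ell+\frac{2k|S|}n,\qquad f_G(S)=\max\{f_0(S),|S\cap G|\}.$$
The function $f_0$ is submodular, so $f_G$ is XOS. For a fixed $S$,
$$\mathbb E\,2^{|S\cap G|}=\sum_{T\subseteq S}\Pr[T\subseteq G]\le(1+k/n)^{|S|}\le2^{2k|S|/n}.$$
Markov's inequality gives $\Pr[f_G(S)\ne f_0(S)]\le2^{-\ell}$.

Since $f_0(G)\le\ell+k/2\le k-1$, all marginals in $G$ under $f_G$ equal $1$. Thus $g(G)=k/2$.

Under $f_0$, a team with $|S|\ge2$ is paid $|S|n/(4k^2)$. Positive utility therefore requires $|S|<4k^2/n$, and then $f_0(S)\le\ell+8k^3/n^2\le9\ell$. Singletons obey the same bound. Since $18\ell/k<20(\ell/n)^{2/3}$, Lemma 2.2 proves the claim. ∎

*Proof of part 2.* Let $b=\lceil(n/\ell)^{1/3}\rceil$ and $A'=\{i:c_i\le f(i)/2\}$. Let $v=\max_{i\in A'}f(i)$, with $v=0$ if $A'=\emptyset$. The algorithm records the empty team and all singletons. If $v>0$, it also does the following.

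1. For $i\in A'$, let $w_i$ be the least integer power of two that is at least $\max\{\sqrt{c_i},\sqrt v/n\}$. Then $w_i\le2\sqrt v$, and there are at most $\log_2n+2$ distinct weights.
2. Split each weight class into *groups* of size $b$, with at most one smaller group per class. There are at most $n/b+\log_2n+2\le4\ell b^2$ groups. Arrange them in at most $4b^2$ *blocks* of at most $\ell$ groups each.
3. Consider each union $X$ of groups from one block, and each power of two $\lambda\in[8\sqrt v,\sqrt{nv}]$. Split $X$ into pieces of weight at most $\lambda/2$, all but at most one of weight at least $\lambda/4$. This is possible because $w_i\le\lambda/4$. Prune each piece at price $\lambda$ and record it.

The algorithm returns the best recorded team.

Let $O$ be optimal with $g(O)>0$, and let $O'=O\cap A'$ and $F=f(O')$. Each agent in $O\setminus A'$ is paid more than $1/2$, so there is at most one. If $i$ is such an agent, subadditivity gives $g(O)\le g(\{i\})+F$. Hence either a singleton is a $\frac12$-approximation, or $F\ge g(O)/2$. It suffices to find utility $\Omega(F/b^2)$ in the latter case.

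Let $\lambda$ be the power of two with $\sqrt F/(32b)<\lambda\le\sqrt F/(16b)$. If $\lambda<8\sqrt v$, some singleton has utility at least $v/2>\lambda^2/128$, as required.

Otherwise $v\le F\le nv$, and the algorithm tries this $\lambda$. By Lemma 2.1, $w(O')\le2\sqrt F+2\sqrt v\le4\sqrt F$. The union $T$ of all groups meeting $O'$ has $w(T)\le4b\sqrt F$, so $f(T)-2\lambda w(T)\ge F/2$. By subadditivity, the part $X$ of $T$ in some block satisfies
$$f(X)-2\lambda w(X)\ge\frac F{8b^2}\ge32\lambda^2.$$
The set $X$ is split into $t\le4w(X)/\lambda+1$ pieces $P$, and
$$\sum_P\big(f(P)-\lambda w(P)\big)\ge32\lambda^2+\lambda w(X)\ge t\lambda^2/4.$$
Thus some piece has $f(P)-\lambda w(P)\ge\lambda^2/4$. After pruning, its reward is at least $\lambda^2/4$. Since $c_i\le w_i^2$, its payment is at most $w(P)/\lambda\le1/2$. Its utility is therefore at least $\lambda^2/8=\Omega(F/b^2)$. ∎

## 6 Hardness of Approximation for Multi-Action, Submodular $f$

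**Theorem 6.1.** *Fix $\varepsilon\in(0,1)$ and an integer $C\ge1$. Unless P = NP, no deterministic polynomial-time algorithm achieves ratio $2^{-n^{1-\varepsilon}}$ for coverage functions, or ratio $n^{-C}$ for normalized unweighted coverage functions.*

**Theorem 6.2.** *Fix $\varepsilon\in(0,1)$. Unless NP = RP, no randomized polynomial-time algorithm achieves expected ratio $n^{-1+\varepsilon}$ for coverage functions.*

In both theorems the coverage function is given explicitly. Both rely on the following gadget.

**Lemma 6.1.** *Suppose we are given a graph on the action set $A$, surpluses $b_i>0$, and costs $c_i\ge2n\max_jb_j$. One can efficiently construct a coverage function with the following properties. For $\alpha\in(0,1)$ and $\tau=(1-\alpha)/\alpha$, the set $S_\alpha$ is a maximum-weight independent set for the weights $b_i-\tau c_i$, and*
$$\tau c(S_\alpha)\le u_P(\alpha)\le\min\{2\tau c(S_\alpha),\,b(S_\alpha)\}.$$
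*Moreover, $u_P(0)=u_P(1)=0$.*

*Proof.* Let $H=2\max_jb_j$. Each edge is an element of weight $H$, covered by its two endpoints. Action $i$ also covers a private element of weight $c_i+b_i-H\deg(i)>0$. If $e(S)$ counts the edges inside $S$, then $f(S)=c(S)+b(S)-He(S)$.

The agent's utility divided by $\alpha$ is $b(S)-\tau c(S)-He(S)$. Deleting an endpoint of an edge inside $S$ strictly increases it. This proves the claim about $S_\alpha$.

Since $\alpha f(S_\alpha)\ge c(S_\alpha)$, we have $\tau c(S_\alpha)\le u_P(\alpha)\le f(S_\alpha)-c(S_\alpha)=b(S_\alpha)$. The remaining bound follows from $f\le2c$ and $1-\alpha\le\tau$. Finally, $S_0=\emptyset$, and at $\alpha=1$ the principal keeps nothing. ∎

In particular, every $i\in S_\alpha$ satisfies $\tau c_i\le b_i$. Below, $G$ is a graph on $N$ vertices with independence number $a(G)$, and $N$ is sufficiently large.

### 6.1 Deterministic Algorithms

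Take integers $1\le\kappa\le N$ and $m\ge3$, and a rational $R>1$. Build a graph with levels $1,\dots,m$. Each odd level is a copy of $G$, and each even level is an edgeless graph on $\kappa$ vertices. Join all pairs of vertices in different levels. Vertices of level $j$ have surplus $R^j$ and cost $K^j$, where $K=2mNR^m$. There are $n\le mN$ actions, so Lemma 6.1 applies.

**Lemma 6.2.** *Suppose that*
$$\beta>\frac N{(R-1)R^{m-3}}.\tag{2}$$
*Given a $\beta$-approximate contract for this instance, one can efficiently select a true statement from "$a(G)>\kappa/R$" and "$a(G)<R\kappa$".*

*Proof.* Let $a_j$ be the independence number of level $j$. Every independent set lies within one level.

We first bound OPT. Choose $j\in\{m-1,m\}$ with $a_j=\max\{a(G),\kappa\}$, and set $\tau=(R^j-R^{j-1})/K^j$. Level $j$ offers weight $a_jR^{j-1}$, which is strictly more than any lower level offers. Hence $c(S_\alpha)\ge K^j$, and $\mathrm{OPT}\ge\tau K^j\ge(R-1)R^{m-2}$.

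Now let $\alpha$ be a $\beta$-approximation, with corresponding $\tau$. By (2), $u_P(\alpha)>NR$. Let $j$ now denote the level containing $S_\alpha$. Lemma 6.1 gives $NR<NR^j$ and $NR<2N\tau K^j$. Thus
$$j\ge2\qquad\text{and}\qquad \tfrac12<\tau K^j\le R^j.$$
Since $K>2R^m$, the index $j$ is the largest one with $\tau K^j\le R^m$. It can therefore be computed from $\alpha$.

The agent weakly prefers level $j$ to level $j-1$. Writing $\theta_i=\tau(K/R)^i$, this means
$$a_jR^j(1-\theta_j)\ge a_{j-1}R^{j-1}(1-\theta_{j-1}).$$
As $0\le1-\theta_j<1-\theta_{j-1}$, we get $Ra_j>a_{j-1}$. This is the first statement if $j$ is odd, and the second if $j$ is even. ∎

*Proof of Theorem 6.1.* **Weighted coverage.** We decide the NP-complete question of whether $a(G_0)\ge k$, where $1\le k\le|V(G_0)|$. Let $G$ consist of two disjoint copies of $G_0$, and set $\kappa=2k-1$ and $R=1+1/N$. Then $\kappa/R>\kappa-1$ and $R\kappa<\kappa+1$. The first statement of Lemma 6.2 thus implies $a(G_0)\ge k$, and the second implies $a(G_0)<k$.

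Fix an integer $t>2/\varepsilon$, and let $m=N^t+3$. All numbers have polynomial bit length. The right side of (2) is at most $N^22^{-N^{t-1}}$. Since $n\le2N^{t+1}$, we have $n^{1-\varepsilon}=o(N^{t-1})$. Hence $\beta=2^{-n^{1-\varepsilon}}$ satisfies (2).

**Unweighted coverage.** Let $G$ be arbitrary, $R=\lceil N^{1/4}\rceil$ and $m=4C+11$. All element weights are polynomially bounded integers, so each element can be replaced by unit-weight copies. The right side of (2) is at most $N^{-C-1}<n^{-C}$.

Apply Lemma 6.2 for each $\kappa=1,\dots,N$. Let $\kappa^*$ be the largest value that yields the first statement, or $0$ if there is none. Then $\max\{1,\kappa^*/R\}\le a(G)<R(\kappa^*+1)$, which determines $a(G)$ within a factor of $O(\sqrt N)$. Approximating $a(G)$ within $N^{1-\delta}$ is NP-hard for every fixed $\delta>0$ [Hås99, Zuc07], so P = NP. ∎

### 6.2 Randomized Algorithms

Call $X\subseteq V(G)$ *good* if it contains a maximum independent set of $G$. Let $m=N^{\lceil3/\varepsilon\rceil}$.

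**Lemma 6.3.** *Suppose a randomized polynomial-time algorithm achieves expected ratio $n^{-1+\varepsilon}$ for coverage functions. Given $X_1,\dots,X_m\subseteq V(G)$, one can choose an index in randomized polynomial time with the following guarantee. If exactly one $X_j$ is good, its index is chosen with probability at most $e^{-m}$.*

*Proof.* Apply Lemma 6.1 to the following graph, with $n=(N+1)m$ and $K=2nm$.

- For $v\in V(G)$ and $t\in[m]$, action $(v,t)$ has surplus $2$ and cost $K^t$. Actions $(u,t)$ and $(v,t')$ are adjacent exactly when $uv\in E(G)$.
- For $j\in[m]$, action $z_j$ has surplus $m$ and cost $K^{m+j}$. It is adjacent to every other $z_{j'}$, and to every $(v,t)$ with $v\notin X_j$.

Say that a contract *votes* for $j$ if $1<\tau K^{m+j}\le m$. Since $K>m$, a contract votes for at most one index. Assume that only $X_{j^*}$ is good.

Whenever some $z_j$ has nonnegative weight, we have $\tau K^m<1$. The $m$ copies of each vertex then have positive weights, with a common total $\sigma>m$. If $j\ne j^*$, an independent set containing $z_j$ has weight at most $(a(G)-1)\sigma+m<a(G)\sigma$. Hence $z_j$ is never chosen. At $\tau=m/(2K^{m+j^*})$, the weight $a(G)\sigma+m/2$ is attainable, so $z_{j^*}$ is chosen. Thus $\mathrm{OPT}\ge m/2$.

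Under any contract, each chosen action $(v,t)$ has $\tau K^t\le2$. Summing a geometric series, these actions contribute at most $4N$ to $\tau c(S_\alpha)$. The action $z_{j^*}$ contributes at most $m$, and at most $1$ unless the contract votes for $j^*$. Therefore
$$u_P(\alpha)\le10N+2m\cdot\mathbb 1[\alpha\text{ votes for }j^*].$$
It follows that the algorithm votes for $j^*$ with probability at least
$$\frac{n^{-1+\varepsilon}}4-\frac{5N}m=\frac1m\Big(\frac{n^\varepsilon}{4(N+1)}-5N\Big)\ge\frac3m.$$
Run it $m^3$ times, and choose an index with the fewest votes. That index has at most $m^2$ votes. By Hoeffding's inequality, $j^*$ receives so few with probability at most $e^{-8m}$. ∎

*Proof of Theorem 6.2.* We maintain a list of vertex sets that contains a good set, starting with $V(G)$. Process the edges one at a time. For an edge $uv$, replace each listed set $X$ by $X-u$ and $X-v$. If $X$ was good, at least one of these is good. Then, while the list has at least $m$ entries, apply Lemma 6.3 to $m$ of them and discard the chosen entry.

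A discard can remove the last good set only if that set is the unique good one among the $m$ entries. There are at most $mN^2$ discards, so a good set survives with probability at least $1-mN^2e^{-m}$. At the end, every listed set is independent. With high probability, the largest is therefore a maximum independent set. Hence NP = RP. ∎

## 7 Approximation Algorithms for Multi-Action, XOS $f$

The exponents in Section 6 are optimal, even for a class larger than XOS.

**Theorem 7.1.** *For subadditive $f$, querying only singletons, one can achieve in polynomial time a ratio of $3^{-n}/(16n)$ deterministically, and an expected ratio of $\Omega(1/(n\log n))$ with randomization.*

*Proof.* Let $b_i=f(i)-c_i$. The agent's utility is nonnegative, so for every $\alpha$,
$$u_P(\alpha)\le f(S_\alpha)-c(S_\alpha)\le b(S_\alpha).\tag{3}$$
We may therefore assume that some $b_i$ is positive.

**Deterministic algorithm.** Number the actions with $b_i>0$ as $1,\dots,r$, in nonincreasing order of $t_i=b_i/f(i)$. Choose $i$ maximizing $3^{-i}b_i$, and output $\alpha=1-t_i/4$. The choice of $i$ gives $\sum_{j<i}b_j\le b_i/2$. With (3), it also gives $\mathrm{OPT}\le3^nb_i$.

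Action $i$ alone gives the agent utility $3b_i/4$, so $b(S_\alpha)\ge3b_i/4$. Hence $S_\alpha$ contains an action $j$ with $i\le j\le r$ and $b_j\ge b_i/(4n)$. Consequently,
$$u_P(\alpha)\ge\frac{t_if(j)}4\ge\frac{b_j}4\ge\frac{b_i}{16n}.$$

**Randomized algorithm.** Let $b^*=\max_ib_i$. By (3), $\mathrm{OPT}\le nb^*$. The agent's optimal utility is convex in $\alpha$, vanishes at $0$, and has slope $f(S_\alpha)$ almost everywhere. Moreover, $i\in S_\alpha$ implies $(1-\alpha)f(i)\le\mathrm{OPT}$. Thus
$$b^*\le\int_0^1f(S_\alpha)\,d\alpha\le\sum_if(i)\int_0^1\mathbb 1[i\in S_\alpha]\,d\alpha\le n\cdot\mathrm{OPT}.$$
Let $\alpha^*$ be optimal, and let $j$ have the largest singleton value in $S_{\alpha^*}$. As in [DLL26], the bounds $f(j)\le f(S_{\alpha^*})\le nf(j)$ give
$$\frac{b^*}{n^2f(j)}\le1-\alpha^*\le\frac{nb^*}{f(j)}.$$
Choose uniformly an action $i$ with $f(i)>0$ and an integer $0\le t\le3\log_2n$. Output $\alpha$ with $1-\alpha=\min\{1,2^tb^*/(n^2f(i))\}$. With probability $\Omega(1/(n\log n))$, we have $(1-\alpha^*)/2\le1-\alpha\le1-\alpha^*$. Since $f(S_\alpha)$ is nondecreasing in $\alpha$, this event gives $u_P(\alpha)\ge\mathrm{OPT}/2$. ∎

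## A Proof of Proposition 3.1

### A.1 The Multi-Prover Proof System

We use the following form of [Fei98, Proposition 2.1.2 and Lemma 2.3.1], also described in [EFS24, Appendix A].

**Lemma A.1 (Feige).** *For every integer $t\ge2$ and every $\gamma>0$, there is a constant $L$ for which the following problem is NP-hard. The input consists of:*

- *finite sets $R$ of random strings and $Q$ of questions;*
- *for each prover $i\in[t]$, a map $q_i:R\to Q$ such that $q_i(r)$ is uniform when $r$ is uniform;*
- *nonempty answer sets $\Sigma_{i,q}$ and label maps $\pi_{r,i}:\Sigma_{i,q_i(r)}\to[L]$.*

*A strategy selects one answer for each pair $(i,q)$. For each $r$, it thereby assigns a label to each prover. The task is to distinguish between two cases:*

- *(Yes) Under some strategy, all $t$ labels agree for every $r$.*
- *(No) Under every strategy, the fraction of strings $r$ for which some two labels agree is at most $\gamma$.*

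### A.2 The Coverage Function

Choose $t$ with $1/(t-1)\le\delta/2$, and set $T=4Mt/\delta$ and $\gamma=\delta/(4T^2)$. We use the construction of [Fei98, EFS24]. The universe is $R\times[t]^L$. There is an agent $(i,q,a)$ for each $i\in[t]$, $q\in Q$ and $a\in\Sigma_{i,q}$. This agent covers
$$\{(r,z):q_i(r)=q,\ z_{\pi_{r,i}(a)}=i\}.$$
With $k=t|Q|$, each agent covers exactly a $1/k$ fraction of the universe.

### A.3 Correctness of the Reduction

**Yes-instances.** Take the $k$ agents corresponding to a strategy whose labels always agree. If the common label at $r$ is $j$, then $(r,z)$ is covered by an agent of prover $z_j$. Thus condition (1) holds.

**No-instances.** Fix $S$ with $x=|S|/k\le M$. Call $(i,q,a)\in S$ *active* at $r$ if $q=q_i(r)$; its label at $r$ is $\pi_{r,i}(a)$. Let $n_r$ count the active agents. For uniform $r$, we have $\mathbb E[n_r]=|S|/|Q|=tx$.

Call $r$ *colliding* if two active agents of different provers have the same label. Consider the random strategy that, independently for each $(i,q)$, picks a uniform answer $a$ with $(i,q,a)\in S$, or an arbitrary answer if there is none. If $r$ is colliding and $n_r\le T$, two labels agree with probability at least $1/T^2$. By soundness and Markov's inequality,
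$$\Pr[r\text{ is colliding}]\le\gamma T^2+\frac{Mt}T=\frac\delta2.$$

Fix a non-colliding $r$. Let $d\le n_r$ be the number of distinct labels of active agents, and let $y=d/t$. Active agents with the same label belong to the same prover, so they cover the same subset of $\{r\}\times[t]^L$. The $d$ distinct subsets constrain different coordinates of $z$. They are therefore independent events, each of probability $1/t$.

The covered fraction of $\{r\}\times[t]^L$ is
$$1-\Big(1-\frac1t\Big)^d\le1-e^{-d/(t-1)}\le\frac t{t-1}(1-e^{-y})\le1-e^{-n_r/t}+\frac\delta2,$$
where the middle inequality uses concavity. An element covered by exactly one agent lies in exactly one of the $d$ subsets. The fraction of such elements is therefore at most
$$\frac dt\Big(1-\frac1t\Big)^{d-1}\le\frac t{t-1}\,ye^{-y}\le\psi(n_r/t)+\frac\delta2.$$

Average over $r$, bounding both fractions by $1$ on colliding strings. Since $1-e^{-y}$ and $\psi$ are nonnegative and concave, and $\mathbb E[n_r/t]=x$, Jensen's inequality gives
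$$f(S)\le1-e^{-x}+\delta\qquad\text{and}\qquad\Delta(S)\le\psi(x)+\delta.$$
This is condition (2). ∎
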